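\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\nc}{nc}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Upper semicontinuous rigid motion invariant valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

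\begin{document}

\begin{abstract}
Hadwiger's theorem describes the continuous rigid motion invariant valuations on convex bodies. If continuity is weakened to upper semicontinuity, curvature integrals such as affine surface area appear. In the plane these valuations were classified by Ludwig in 2000.

We give the classification in every dimension. Each such valuation is a linear combination of intrinsic volumes plus the integral, over the normal cycle, of a function of the generalized principal curvatures. The integrands that occur are the continuous symmetric functions that are concave in the sense of Morrey.

Concave functions of the densities of flag area measures provide explicit examples.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General background}

Let $\K^n$ be the space of non-empty compact convex subsets of $\R^n$, called \emph{bodies}, with the Hausdorff metric. A function $\varphi:\K^n\to\R$ is a \emph{valuation} if
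\[
\varphi(K)+\varphi(L)=\varphi(K\cup L)+\varphi(K\cap L)
\]
whenever $K\cup L$ is convex. We put $\varphi(\emptyset)=0$. We call $\varphi$ \emph{invariant} if it is unchanged by translations and by $\SO(n)$, and \emph{simple} if it vanishes on bodies of dimension less than $n$. By Hadwiger's theorem \cite{hadwiger}, the continuous invariant valuations are the linear combinations of the intrinsic volumes $V_0,\dots,V_n$.

Affine surface area is an invariant valuation that vanishes on polytopes, so it is not continuous. Lutwak \cite{lutwak} proved that it is \emph{upper semicontinuous}, that is, $\limsup\varphi(K_j)\le\varphi(K)$ whenever $K_j\to K$. Ludwig and Reitzner \cite{lr99} showed that, together with $V_0$ and $V_n$, it accounts for all upper semicontinuous valuations invariant under volume preserving affine maps; see \cite{lr10} for the centro-affine case. For the smaller group of rigid motions there are many more examples \cite{ludwig01}. In the plane they are all known.

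\begin{proposition}[Ludwig \cite{ludwig00}]\label{prop_ludwig}
The upper semicontinuous rigid motion invariant valuations on $\K^2$ are the functionals
\[
c_0V_0(K)+c_1V_1(K)+c_2V_2(K)+\int_{\partial K}f(\kappa)\,d\HH^1,
\]
where $\kappa$ is the curvature and $f:[0,\infty)\to[0,\infty)$ is concave, with $f(0)=\lim_{t\to0}f(t)=0$ and $\lim_{t\to\infty}f(t)/t=0$.
\end{proposition}

To our knowledge, the corresponding problem has remained open for every $n\ge3$. Two features of the planar and affine cases are missing there. First, there is no homogeneous hypersurface, like a circle or an ellipsoid, with arbitrarily prescribed curvature data. Second, subtracting intrinsic volumes does not make the valuation simple. Cutting a body by a hyperplane creates a curved edge, and this edge contributes to the value.

Our approach resembles the method by which Abardia-Ev\'equoz, Bernig and Dann \cite{abd} classified smooth flag area measures. They write a valuation as an integral over the normal cycle, use invariance to reduce to a single tangent space, and determine the integrand by testing on bodies whose normal cycle has a prescribed Lagrangian tangent plane \cite[Theorem 2.3]{abd}. They arrive at integrals of mixed discriminants of the generalized shape operator \cite[Theorem 5.2]{abd}. Since their integrands come from differential forms, they are linear in the Pl\"ucker coordinates of the tangent plane. Our integrands are nonlinear. The main new task is to prove that an integrand exists, which in \cite{abd} is part of the definition of smoothness.

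\subsection{Results of the present paper}

Throughout, $n\ge2$, $N:=n-1$, and $B$ is the unit ball. The \emph{normal cycle} of $K\in\K^n$, regarded as a set, is
\[
\nc(K):=\{(x,u)\in K\times S^N:\ \ip{y-x}{u}\le0\text{ for all }y\in K\}.
\]
The map $(x,u)\mapsto x+u$ identifies it with the $C^{1,1}$ hypersurface $\Sigma_K:=\partial(K+B)$. The principal curvatures $k_1,\dots,k_N$ of $\Sigma_K$ exist almost everywhere and lie in $[0,1]$. The numbers $\kappa_i=k_i/(1-k_i)\in[0,\infty]$ are the generalized curvatures of $K$ \cite{zaehle}. They are the tangents of the Jordan angles between the tangent plane of $\nc(K)$ and $u^\perp\times\{0\}$. For a polytope, $(k_1,\dots,k_N)\in\{0,1\}^N$ almost everywhere.

For a continuous symmetric function $G:[0,1]^N\to\R$ set
\[
Z_G(K):=\int_{\Sigma_K}G(k_1,\dots,k_N)\,d\HH^N .
\]
If $A$ is a symmetric $N\times N$ matrix with $0\le A\le I$, we write $G(A)$ for the value of $G$ at its eigenvalues.

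\begin{definition}
The function $G$ is \emph{Morrey concave} if
\begin{equation}\label{eq_morrey}
\int_{[0,1]^N}G(A+D^2\psi)\,dy\le G(A)
\end{equation}
for all symmetric $A$ and all smooth $\Z^N$-periodic functions $\psi$ with $0<A+D^2\psi<I$ everywhere.
\end{definition}

Up to sign and the constraint, this is the quasiconvexity condition of the calculus of variations \cite{morrey,meyers}. Our first theorem adapts the classical semicontinuity criterion to the normal cycle.

\begin{maintheorem}[Construction]\label{thm_construction}
For every continuous symmetric $G$, the functional $Z_G$ is an invariant valuation. It is upper semicontinuous if and only if $G$ is Morrey concave.
\end{maintheorem}

The main result says that there are no other examples.

\begin{maintheorem}[Classification]\label{thm_main}
A function $\varphi:\K^n\to\R$ is an upper semicontinuous invariant valuation if and only if
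\[
\varphi=c_0V_0+\dots+c_nV_n+Z_G,
\]
where $c_0,\dots,c_n\in\R$ and $G:[0,1]^N\to\R$ is continuous, symmetric, Morrey concave and zero on $\{0,1\}^N$. The constants $c_i$ and the function $G$ are uniquely determined by $\varphi$.
\end{maintheorem}

Condition \eqref{eq_morrey} is not a pointwise condition. The next theorem gives a necessary and a sufficient condition that are easier to check.

\begin{maintheorem}[Properties]\label{thm_properties}
\leavevmode
\begin{enumerate}
\item[(i)] A Morrey concave function is concave in each variable. In particular $G\ge0$ in Theorem \ref{thm_main}.
\item[(ii)] If $G(A)$ is a concave function of the minors of $A$, then $G$ is Morrey concave.
\item[(iii)] The valuation in Theorem \ref{thm_main} is simple if and only if $c_0=\dots=c_{n-1}=0$ and $G$ vanishes whenever one of its arguments equals $1$.
\end{enumerate}
\end{maintheorem}

\begin{remark}\leavevmode
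\begin{enumerate}
\item For $n=2$, Morrey concavity is concavity. The substitution $f(\kappa)=(1+\kappa)G(\kappa/(1+\kappa))$ gives the integrands of Proposition \ref{prop_ludwig}.
\item For $E\in\Gr_p(\R^N)$, let $d(A,E)$ be the vector of coefficients of the polynomial
\[
(\alpha,\beta)\mapsto\det\big((\alpha\Pi_E+\beta\Pi_{E^\perp})(I-A)+A\big),
\]
where $\Pi_E$ is the orthogonal projection. By \cite[Theorem 5.2]{abd}, the densities of the flag area measures $S_k^{(p),i}$ are linear combinations of its entries. These entries are linear in the minors of $A$. So every continuous concave function $\Gamma$ yields an upper semicontinuous invariant valuation, with $G(A)=\int\Gamma(d(A,E))\,dE$.
\item For $n\ge3$ the normal cycle cannot be replaced by the smooth part of the boundary. For example, for $n=3$ the function $G=\sqrt{k_1k_2(k_1+k_2-2k_1k_2)}$ satisfies (ii). The valuation $Z_G$ vanishes on polytopes but is positive on a flat disc.
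\end{enumerate}
\end{remark}

Two tools in the proof come from earlier work. Packing many copies of a small piece of boundary onto one body is the device of \cite{ludwig00,lr99}. Defining an integrand by a supremum over small cubes is familiar from relaxation theory \cite{bfm}. The new ingredient is a set function on $\R^n\times S^N$ that is subadditive under cuts in the position variable and in the normal variable. It takes the place of simplicity.

\subsection*{Plan of the paper}
Section \ref{sec_prelim} collects facts about normal cycles and support functions. In Section \ref{sec_polytopes} we reduce to valuations that vanish on polytopes. In Section \ref{sec_local} we construct the set function, and in Section \ref{sec_integrand} we compute its density. The theorems are proved in Section \ref{sec_proofs}.

\section{Normal cycles and support functions}\label{sec_prelim}

We refer to \cite{schneider} for standard facts on convex bodies. We write $h_K$ for the support function of $K$, $F(K,u)$ for its face in direction $u$, and $\pi(x,u)=x$. If $K_j\to K$, every limit of points of $\nc(K_j)$ lies in $\nc(K)$. A body is \emph{smooth} if its boundary is $C^\infty$ with positive curvature. The letter $c$ denotes positive constants depending only on $n$.

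For $(x,u),(\tilde x,\tilde u)\in\nc(K)$ we have $\ip{x-\tilde x}{u-\tilde u}\ge0$. Hence the identification of $\nc(K)$ with $\Sigma_K$ is bi-Lipschitz, and the Gauss map $\nu(x+u)=u$ of $\Sigma_K$ is $1$-Lipschitz. Let $m_K$ be the measure $\HH^N$ on $\Sigma_K$, viewed also as a measure on $\nc(K)$.

\emph{Coordinates centred at} $(x_0,u_0)\in\nc(K)$ are positively oriented orthonormal coordinates with $x_0=0$ and $u_0=e_n$. For a vector $v$ we write $v=(v',v_n)$. Since $K+B$ contains $B$, the upper part of $\Sigma_K$ is a graph
\begin{equation}\label{eq_graph}
y\mapsto(y,1-w(y)),\qquad |y|<1,
\end{equation}
where $w$ is convex and locally $C^{1,1}$, and $0\le w(y)\le|y|^2$. Thus $y=x'+u'$ parametrizes $\nc(K)$ near $(x_0,u_0)$, and we speak of the part of $\nc(K)$ \emph{over} a set of values of $y$. In particular, a ball of radius $\rho\le1$ centred on $\nc(K)$ has $m_K$-measure at least $c\rho^N$. We put $Q_r:=[-r/2,r/2]^N$.

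\begin{lemma}\label{lem_approx}
For every body $K$ there are smooth bodies $K_j\to K$ such that $Z_G(K_j)\to Z_G(K)$ for every continuous symmetric $G$.
\end{lemma}

\begin{proof}
Assume $0\in K$. The gauge $g$ of $K+B$ is locally $C^{1,1}$ away from the origin. Average $g\circ\theta$ over $\theta\in\SO(n)$ with a smooth probability density supported within $1/j$ of the identity, and add $|\cdot|/j$. This gives convex functions $g_j$ that are smooth away from the origin. On the unit sphere, $\nabla g_j\to\nabla g$ uniformly and $D^2g_j$ is bounded. Along a subsequence, $D^2g_j\to D^2g$ almost everywhere.

The second fundamental form of $\{g_j=1\}$ is the restriction of $D^2g_j/|\nabla g_j|$ to the tangent space, and it is positive definite. It is at most $1+o(1)$, because the bound $1$ holds for each $g\circ\theta$, whose level set and tangent spaces are uniformly close to those of $g_j$. After dilations by factors tending to $1$, all principal curvatures lie in $(0,1)$. The dilated bodies therefore have the form $K_j+B$ with $K_j$ smooth. Dominated convergence in polar coordinates finishes the proof.
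\end{proof}

\begin{lemma}\label{lem_support}
\leavevmode
\begin{enumerate}
\item[(i)] A positively $1$-homogeneous function that agrees with a support function near each unit vector is a support function.
\item[(ii)] If $\min(h_K,h_L)$ is a support function, then it equals $h_{K\cap L}$, and $K\cup L$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function is convex on every line that misses the origin, and by continuity on every line.

(ii) The first assertion is clear. Let $h=\min(h_K,h_L)$, and suppose that $z\in\conv(K\cup L)$ lies in neither body. There are $u_1,u_2$ with
\[
h_K(u_1)<\ip z{u_1}\le h_L(u_1),\qquad h_L(u_2)<\ip z{u_2}\le h_K(u_2).
\]
At some $u\in[u_1,u_2]$ we have $h_K(u)=h_L(u)$, and so $h(u)\ge\ip zu$. But the convex function $h-\ip z\cdot$ is negative at $u_1$ and at $u_2$, a contradiction.
\end{proof}

\section{Restriction to polytopes}\label{sec_polytopes}

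Invariant valuations on polytopes are the subject of a recent preprint of Knoerr \cite{knoerr}, and we claim no novelty for the following statement. We include a short proof so that the paper is self-contained. The reduction to prisms follows the usual proof of Hadwiger's theorem \cite{klain_rota}.

\begin{proposition}\label{prop_polytopes}
On polytopes, an upper semicontinuous invariant valuation $\varphi$ is a linear combination of $V_0,\dots,V_n$.
\end{proposition}

\begin{proof}
We use induction on $n$. The case $n=1$ holds because an additive function that is bounded above near $0$ is linear.

Let $n\ge2$. Apply the induction hypothesis in a hyperplane and subtract intrinsic volumes. We may then assume that $\varphi$ vanishes on lower-dimensional polytopes and on the unit cube, and we must show that it vanishes on all polytopes. Note that $\varphi$ now respects every linear relation that holds almost everywhere among indicator functions of polytopes.

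The induction hypothesis, applied to $K\mapsto\varphi(K\times[0,t])$, gives $\varphi(P\times[0,t])=\gamma(t)V_{n-1}(P)$ for polytopes $P\subset\R^{n-1}$. The function $\gamma$ is additive, bounded above near $0$, and zero at $1$. Hence $\varphi$ vanishes on right prisms. Moreover, $\varphi$ takes the same value on a simplex and on its mirror image. Indeed, by Sah's lemma \cite[Chapter 8]{klain_rota}, a simplex can be dissected into polytopes each of which has a hyperplane of symmetry.

Next, $\varphi$ is continuous on the set of polytopes that are intersections of at most $m$ half-spaces. To see this, let $P_j\to P$ in this set, and dissect a fixed large cube into $P_j$ and $m$ further polytopes with boundedly many vertices. Along a subsequence, all non-empty pieces converge to polytopes, and the limits again dissect the cube. The sum of the values of $\varphi$ on the pieces is constant, and each summand is upper semicontinuous. So each summand converges to the value at its limit.

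Let $F$ be an $(n-1)$-simplex. Slice $\conv(y,F)$ at integer heights by hyperplanes orthogonal to $y$. There are $O(|y|)$ slices, with bounded diameter and boundedly many facets. All but boundedly many of them are within $O(1/|y|)$ of a right prism. By continuity and compactness,
\begin{equation}\label{eq_cone}
\varphi(\conv(y,F))=o(|y|),\qquad |y|\to\infty .
\end{equation}

Finally, let $T$ be an $n$-simplex with facets $F_0,\dots,F_n$. For every $y$,
\[
\varphi(T)=\sum_{i=0}^n\epsilon_i(y)\,\varphi(\conv(y,F_i)),
\]
where $\epsilon_i(y)=1$ if $y$ is on the same side of $\aff F_i$ as $T$, and $\epsilon_i(y)=-1$ otherwise. Average this identity over $y\in RB$. The $i$-th term is odd under the reflection $\sigma_i$ in $\aff F_i$, so only $RB\setminus\sigma_i(RB)$ contributes to its average. This set has relative volume $O(1/R)$. By \eqref{eq_cone} the average tends to $0$ as $R\to\infty$. Hence $\varphi(T)=0$.
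\end{proof}

\section{Localization}\label{sec_local}

In this section and the next, $\varphi$ is an upper semicontinuous invariant valuation that vanishes on polytopes. Since polytopes are dense, $\varphi\ge0$. By compactness, $\varphi$ is bounded on the bodies contained in a fixed ball. The letter $C$ denotes constants depending only on $n$ and $\varphi$.

\subsection{Singular points and singular directions}

Let $\sing L$ be the set of points of $L$ near which $L$ does not coincide with a polytope. Let $\sing^*L$ be the set of unit vectors near which $h_L$ does not coincide with the support function of a polytope. Both sets are compact.

Suppose that $W\subset S^N$ is compact and disjoint from $\sing^*L$. Then the faces $F(L,u)$, $u\in W$, are polytopes with finitely many vertices altogether. Their convex hull is a polytope $P\subset L$ with $h_P=h_L$ on $W$. In particular, $L$ is a polytope if $\sing^*L=\emptyset$.

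\begin{lemma}\label{lem_fibres}
\leavevmode
\begin{enumerate}
\item[(i)] If $u\in\sing^*L$, then $F(L,u)$ meets $\sing L$.
\item[(ii)] If $x\in\sing L$, then $x\in F(L,u)$ for some $u\in\sing^*L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise $F(L,u)$ is covered by the interiors of finitely many boxes that meet $L$ in polytopes. These interiors also cover $F(L,v)$ for $v$ near $u$. So near $u$, $h_L$ is the support function of the convex hull of these polytopes.

(ii) Otherwise a neighbourhood of the set of unit normals at $x$ is covered by finitely many polyhedral cones on each of which $h_L$ is linear. Let $P\supset L$ be the intersection of the supporting half-spaces of $L$ whose normals are the generators of these cones. Then $\ip zu\le h_L(u)$ for $z\in P$ and all $u$ in the cones. If $z\notin L$ is close to $x$, the direction $u$ from its nearest point in $L$ to $z$ lies in one of the cones, and $\ip zu>h_L(u)$. Hence $L=P$ near $x$, a contradiction.
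\end{proof}

\begin{lemma}[Excision]\label{lem_excision}
\leavevmode
\begin{enumerate}
\item[(i)] If $P$ is a polytope and $\sing L\subset\inte P$, then $\varphi(L\cap P)=\varphi(L)$.
\item[(ii)] Let $\Omega_1,\dots,\Omega_M\subset S^N$ be disjoint open sets whose union contains $\sing^*L$. Let $L_1,\dots,L_M$ be bodies with $\sing^*L_i\subset\Omega_i$ and $h_{L_i}=h_L$ on $\Omega_i$. Then $\varphi(L)=\sum_i\varphi(L_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\sigma\mapsto\varphi(L\cap\sigma)-\varphi(L\cap P\cap\sigma)$ is a valuation on boxes. It vanishes on all sufficiently small boxes, since for those either $\sigma\subset P$, or $L\cap\sigma$ is a polytope or empty. So it vanishes identically.

(ii) Choose compact sets $\Omega_i'\subset\Omega_i$ containing $\sing^*L_i$ in their interiors. Choose a polytope $P\subset L$ with $h_P=h_L$ outside $\bigcup\Omega_i'$.

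Let first $M=1$. By comparing both bodies with $\conv(L\cup L_1)$, we may assume $L_1\subset L$. Then $h_L=\max(h_{L_1},h_P)$. The function $\min(h_{L_1},h_P)$ equals $h_P$ on $\Omega_1$ and $h_{L_1}$ outside $\Omega_1'$. By Lemma \ref{lem_support}, $L_1\cup P=L$ and $L_1\cap P$ is a polytope. Hence $\varphi(L)=\varphi(L_1)$.

In general, for $J\subset\{1,\dots,M\}$ let $h_J$ equal $h_L$ on $\bigcup_{i\in J}\Omega_i$ and $h_P$ elsewhere. By Lemma \ref{lem_support}, $h_J$ is the support function of a body $L_J$, and unions and intersections of these bodies correspond to those of the index sets. Since $\varphi(L_\emptyset)=0$, we get $\varphi(L)=\sum_i\varphi(L_{\{i\}})$. By the first case, $\varphi(L_{\{i\}})=\varphi(L_i)$.
\end{proof}

The next lemma splits a body while changing it only slightly.

\begin{lemma}[Splitting]\label{lem_split}
Let $L$ be a body, $\eps>0$, $v$ a unit vector and $\ell$ an affine function. Each of the following conditions can be met by bodies $L^+,L^-$ within distance $\eps$ of $L$ such that $\varphi(L)\le\varphi(L^+)+\varphi(L^-)$:
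\begin{enumerate}
\item[(i)] $\sing^*L^\pm\subset\sing^*L\cap\{u:\pm\ip uv\ge-\eps\}$;
\item[(ii)] $\sing L^\pm\subset\sing L\cap\{x:\pm\ell(x)\ge-\eps\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose polytopes $P^\pm\subset L\mp\eps v$ at distance less than $\eps^2$ from $L\mp\eps v$, and put $L^\pm=\conv(L\cup P^\pm)$. We have $h_{P^\pm}>h_L$ where $\pm\ip uv<-\eps$, which gives the inclusions. We also have $h_{P^\pm}\le h_L$ where $\pm\ip uv\ge0$, so $\min(h_{L^+},h_{L^-})=h_L$. By Lemma \ref{lem_support},
\[
\varphi(L)=\varphi(L^+)+\varphi(L^-)-\varphi(L^+\cup L^-)\le\varphi(L^+)+\varphi(L^-).
\]

(ii) We may assume that $L$ is not a point, and we work in $\aff L$. Let $g$ be the gauge of $L$ with respect to a relative interior point. For small $\delta>0$, the set $\{g\le1\pm\delta\ell\}$ is a body. It contains $L\cap\{\pm\ell\ge0\}$ and misses the compact set $\{g=1,\ \pm\ell\le-\eps\}$. Choose a polytope $P^\pm$ that contains it and still misses that compact set, and put $L^\pm=L\cap P^\pm$.

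Near each of its points with $\pm\ell<-\eps$, the body $L^\pm$ coincides with $P^\pm$. This gives the inclusions. Since $L^\pm\supset\{g\le1-\delta\max_L|\ell|\}$, it is close to $L$ for small $\delta$. Finally $L^+\cup L^-=L$, and $\varphi(L^+\cap L^-)\ge0$.
\end{proof}

\subsection{A set function on the sphere bundle}

\begin{definition}
A body $L$ is \emph{carried by} an open set $U\subset\R^n\times S^N$ if $U$ contains every $(x,u)\in\nc(L)$ with $u\in\sing^*L$. For a compact set $S\subset\R^n\times S^N$ let
\[
\Phi(S):=\inf_{U\supset S\text{ open}}\ \sup\{\varphi(L):L\text{ is carried by }U\}.
\]
\end{definition}

The function $\Phi$ is non-negative, monotone and invariant under proper rigid motions. Moreover $\Phi(\emptyset)=0$ and $\varphi(K)\le\Phi(\nc(K))$. We write $S_\rho$ for the open $\rho$-neighbourhood of $S$. By definition,
\begin{equation}\label{eq_outer}
\limsup_j\Phi(S^j)\le\Phi(S)\qquad\text{if }S^j\subset S_{\rho_j}\text{ and }\rho_j\to0 .
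\end{equation}

We call two sets \emph{separated} if $\ip{\tilde x-x}u<0$ whenever $(x,u)$ lies in one of them and $(\tilde x,\tilde u)$ lies in the other. Separated compact sets have separated neighbourhoods.

\begin{lemma}[Gluing]\label{lem_glue}
Let $U_1,\dots,U_M$ be non-empty, pairwise separated open sets with union $U$, and let $L_i$ be carried by $U_i$. Let $P$ be a polytope, possibly empty, with $\ip{y-x}u<0$ for all $y\in P$ and $(x,u)\in U$. Then there is a body $L$ carried by $U$ such that
\[
P\subset L\subset\conv(P\cup\pi(U)),\qquad \varphi(L)=\sum_i\varphi(L_i).
\]
\end{lemma}

\begin{proof}
We first arrange that $L_i\subset\conv\pi(U_i)$. If $L_i$ is a polytope, replace it by a point of $\pi(U_i)$. If $\sing^*L_i=S^N$, there is nothing to do.

Otherwise choose compact neighbourhoods $\Omega''\subset\inte\Omega'$ of $\sing^*L_i$, with $\Omega'\neq S^N$, such that $U_i$ contains all $(x,u)\in\nc(L_i)$ with $u\in\Omega'$. Let $P_i$ be the polytope spanned by the faces $F(L_i,u)$ with $u\in\Omega'\setminus\inte\Omega''$. By Lemma \ref{lem_support}, the function equal to $h_{L_i}$ on $\Omega'$ and to $h_{P_i}$ outside $\Omega''$ is the support function of a body. This body is carried by $U_i$, and all its faces lie in $\conv\pi(U_i)$. By Lemma \ref{lem_excision}(ii), $\varphi$ has the same value on it as on $L_i$. We replace $L_i$ by it.

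Now put $L=\conv(P\cup L_1\cup\dots\cup L_M)$, so that $\sing^*L\subset\bigcup\sing^*L_i$. Let $\Omega_i$ be the open set of those $u$ for which $F(L_i,u)\times\{u\}\subset U_i$. It contains $\sing^*L_i$. By separation, the sets $\Omega_i$ are disjoint, and $F(L,u)=F(L_i,u)$ for $u\in\Omega_i$. So $L$ is carried by $U$, and Lemma \ref{lem_excision}(ii) gives the formula.
\end{proof}

\begin{corollary}\label{cor_glue}
\leavevmode
\begin{enumerate}
\item[(i)] For pairwise separated compact sets, $\Phi(\bigcup S^i)\ge\sum\Phi(S^i)$.
\item[(ii)] If $K$ has interior points, then $\Phi(\nc(K))=\varphi(K)$.
\item[(iii)] Let $r\le1$, and suppose that there is $(x_0,u_0)$ such that every $(x,u)\in S$ satisfies
\[
|x-x_0|\le r,\qquad|u-u_0|\le r,\qquad|\ip{x-x_0}{u_0}|\le r^2 .
\]
Then $\Phi(S)\le Cr^N$. This applies to each compact subset of a normal cycle of diameter at most $r$.
\end{enumerate}
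\end{corollary}

\begin{proof}
Part (i) is immediate from Lemma \ref{lem_glue}.

(ii) Take a polytope $P\subset\inte K$ within $\eps$ of $K$, and apply Lemma \ref{lem_glue} with $M=1$ to a small neighbourhood of $\nc(K)$. This shows that $\Phi(\nc(K))$ is at most the supremum of $\varphi$ over the bodies within $\eps$ of $K$. Let $\eps\to0$ and use upper semicontinuity.

(iii) Choose at least $cr^{-N}$ points $e\in S^N$ at mutual distance at least $6r$. For each of them, take a rigid copy of $S$ in which $(x_0,u_0)$ is moved to $(e,e)$. If $(x,u)$ and $(\tilde x,\tilde u)$ lie in the copies at $e$ and $\tilde e$, and $d=|e-\tilde e|$, then
\begin{align*}
\ip{\tilde x-x}u&=\ip{\tilde e-e}u+\ip{\tilde x-\tilde e}u-\ip{x-e}u\\
&\le\Big(-\frac{d^2}2+dr\Big)+\big(r^2+r(d+r)\big)+2r^2<0 .
\end{align*}
So the copies are separated. By Lemma \ref{lem_glue}, the value of $\Phi$ on their union is at most $\sup\{\varphi(L):L\subset3B\}$. Now use (i).

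For the last assertion, note that two points of a normal cycle satisfy
\[
0\le\ip{x_0-x}{u_0}\le\ip{x-x_0}{u-u_0}. \qedhere
\]
\end{proof}

\subsection{Subadditivity}

A \emph{cell} of $K$ is a set $\nc(K)\cap(X\times\Lambda)$, where $X$ is a polytope and $\Lambda$ is a polyhedral cone contained in an orthant of some orthonormal basis. A \emph{cut in $u$} replaces a set $S$ by the two sets $S^\pm=S\cap\{\pm\ip uv\ge0\}$, where $v\in S^N$. A \emph{cut in $x$} replaces it by $S^\pm=S\cap\{\pm\ell(x)\ge0\}$, where $\ell$ is affine. Cuts of a cell are cells.

\begin{proposition}\label{prop_subadd}
The inequality $\Phi(S)\le\Phi(S^+)+\Phi(S^-)$ holds for every cut in $u$ of a compact set, and for every cut in $x$ of a cell.
\end{proposition}

\begin{proof}
Consider a cut in $u$, and let $U^\pm\supset S^\pm$ be open. The set
\[
U=\big(U^+\cup\{\ip uv<0\}\big)\cap\big(U^-\cup\{\ip uv>0\}\big)
\]
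is a neighbourhood of $S$. Let $L$ be carried by $U$, and take $L^\pm$ from Lemma \ref{lem_split}(i). As $\eps\to0$, any limit of points of $\nc(L^\pm)$ with direction in $\sing^*L^\pm$ is a point $(x,u)\in\nc(L)$ with $u\in\sing^*L$ and $\pm\ip uv\ge0$. Such a point lies in $U^\pm$. So $L^\pm$ is carried by $U^\pm$ for small $\eps$, and the inequality follows.

For cuts in $x$, say that $L$ is \emph{$x$-carried} by $U$ if $U$ contains every $(x,u)\in\nc(L)$ with $x\in\sing L$. Define $\Phi'$ like $\Phi$, using this notion. The same argument, with Lemma \ref{lem_split}(ii), shows that $\Phi'$ is subadditive under cuts in $x$. It remains to prove that $\Phi'(S)=\Phi(S)$ for a cell $S=\nc(K)\cap(X\times\Lambda)$. We may assume $S\neq\emptyset$, and we may disregard polytopes in the suprema.

\emph{Proof of $\Phi'(S)\le\Phi(S)$.} Let $L_j$ be $x$-carried by $S_{1/j}$. Choose polytopes $P_j\to K\cap X$ with $P_j\supset(K\cap X)+\frac2jB$, and put $M_j=L_j\cap P_j$. Then $\sing L_j\subset\inte P_j$, so $\varphi(M_j)=\varphi(L_j)$ by Lemma \ref{lem_excision}(i).

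It suffices to show that $M_j$ is eventually carried by any given neighbourhood of $S$. Let $(x_j,u_j)\in\nc(M_j)$ with $u_j\in\sing^*M_j$. By Lemma \ref{lem_fibres}(i), the face $F(M_j,u_j)$ contains a point $\tilde x_j\in\sing M_j\subset\sing L_j$. Since $\tilde x_j\in\inte P_j$, the pair $(\tilde x_j,u_j)$ lies in $\nc(L_j)$, and hence in $S_{1/j}$. Any limit $(x,\tilde x,u)$ of $(x_j,\tilde x_j,u_j)$ therefore satisfies
\[
(\tilde x,u)\in S,\qquad x\in K\cap X,\qquad\ip xu=\ip{\tilde x}u .
\]
Thus $(x,u)\in S$, as required.

\emph{Proof of $\Phi(S)\le\Phi'(S)$.} Let $L_j$ be carried by $S_{1/j}$. Choose a vector $e$ with $\ip ue\ge1$ for all unit vectors $u\in\Lambda$, and $R$ with $K\subset\inte(RB)$. Put $K'=(K+\Lambda^\circ)\cap RB$, where $\Lambda^\circ$ is the polar cone. Then $h_{K'}=h_K$ on $\Lambda$. The normals of $K'$ at a point of $K$ are those normals of $K$ that lie in $\Lambda$.

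Choose polytopes $P_j\subset K'-j^{-1/2}e$ with $P_j\to K'$. On $\sing^*L_j$ we have $h_{L_j}\ge h_{K'}-O(1/j)$. So for large $j$, we have $h_{P_j}<h_{L_j}$ on a neighbourhood of $\sing^*L_j$. Put $M_j=\conv(L_j\cup P_j)$. Then $\sing^*M_j=\sing^*L_j$, and $\varphi(M_j)=\varphi(L_j)$ by Lemma \ref{lem_excision}(ii).

Let $(x_j,v_j)\in\nc(M_j)$ with $x_j\in\sing M_j$. By Lemma \ref{lem_fibres}(ii), there is $u_j\in\sing^*L_j$ with $x_j\in F(M_j,u_j)=F(L_j,u_j)$. Hence $(x_j,u_j)\in S_{1/j}$, and any limit $(x,v)$ of $(x_j,v_j)$ has $x\in K\cap X$. Since $P_j\subset M_j$, the vector $v$ is normal to $K'$ at $x$. So $(x,v)\in S$. Thus $M_j$ is eventually $x$-carried by any given neighbourhood of $S$.
\end{proof}

\begin{corollary}\label{cor_mass}
Every cell $S$ of $K$ satisfies $\Phi(S)\le C\,m_K(S)$.
\end{corollary}

\begin{proof}
Cut $S$ by a cubical grid of mesh $\rho$ in $x$. Cut it also by a cubical grid of mesh $\rho$ in the central projection of $u$ onto the tangent plane at the centre of the orthant. The resulting cells have diameter at most $c\rho$, and each ball of radius $\rho$ meets boundedly many of them.

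Choose a point in each non-empty cell. The balls of radius $\rho$ about these points have bounded overlap, lie in $S_\rho$, and have measure at least $c\rho^N$. So there are at most $C\rho^{-N}m_K(S_\rho)$ non-empty cells. Proposition \ref{prop_subadd} and Corollary \ref{cor_glue}(iii) give $\Phi(S)\le Cm_K(S_\rho)$. Let $\rho\to0$.
\end{proof}

\section{The integrand}\label{sec_integrand}

In this section we define $G$ as the density of $\Phi$ along a prescribed tangent plane, and we prove that $\varphi=Z_G$.

\subsection{Definition and continuity}

Let $a\in[0,1]^N$ and $A=\diag(a)$. For small $r,\delta>0$, let $M(a,r,\delta)$ be the set of $(x,u)\in\R^n\times S^N$ with $u_n\ge0$ for which some $y\in Q_r$ satisfies
\[
|x'-(I-A)y|\le\delta r,\qquad|u'-Ay|\le\delta r,\qquad\big|x_n+\tfrac12\ip{(I-A)y}{Ay}\big|\le\delta r^2 .
\]

\begin{definition}\label{def_G}
$\displaystyle G(a):=\lim_{\delta\to0}\ \limsup_{r\to0}\ r^{-N}\,\Phi(M(a,r,\delta))$.
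\end{definition}

The limit exists by monotonicity, and $0\le G\le C$ by Corollary \ref{cor_glue}(iii). Invariance under signed permutation matrices of determinant $1$ shows that $G$ is symmetric. The inclusion
\begin{equation}\label{eq_incl}
M(b,r,\delta)\subset M(a,r,\delta+c|a-b|)
\end{equation}
shows that $G$ is upper semicontinuous.

\begin{lemma}\label{lem_model}
Let $r$ be small and $\delta\le1$. Suppose that, in coordinates centred at a point of $\nc(K)$, we have $|u'-Ay|\le\delta r$ over $Q_{2r}$. Then the part of $\nc(K)$ over $Q_{(1+\delta)r}$ lies in $M(a,r,c(\delta+r))$.
\end{lemma}

\begin{proof}
We have $x'=y-u'$. In the notation of \eqref{eq_graph}, $\nabla w=u'/u_n=Ay+O((\delta+r)r)$. Up to errors $O((\delta+r)r^2)$, it follows that $w=\frac12\ip{Ay}y$ and $1-u_n=\frac12|Ay|^2$. To the same accuracy, $x_n=1-w-u_n=-\frac12\ip{(I-A)y}{Ay}$. Finally, replace $y$ by the nearest point of $Q_r$.
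\end{proof}

The next proposition packs copies of $M(a,r,\delta)$ along a smooth body. Entries of $a$ equal to $0$ or $1$ are allowed.

\begin{proposition}\label{prop_pack}
Let $a\in[0,1]^N$, $\gamma\in(0,1)^N$, $t\in(0,1)$ and $b=(1-t)a+t\gamma$. Let $K$ be smooth. Take coordinates centred at a point of $\nc(K)$ in which the shape operator of $\Sigma_K$ at that point is $\diag(b)$. Then for all small $\rho$, the part $S$ of $\nc(K)$ over $Q_\rho$ satisfies
\[
\Phi(S)\ge(1-t)^NG(a)\rho^N .
\]
\end{proposition}

\begin{proof}
Let $(p(Y),e(Y))$ be the point of $\nc(K)$ over $Y$. Choose $g(Y)\in\SO(n)$, depending continuously on $Y$, with $g(0)=I$ and $g(Y)e_n=e(Y)$. Let $M_Y$ be the image of $M(a,r,\delta)$ under the motion $x\mapsto p(Y)+g(Y)x$. Put $s=1/(1-t)$.

\emph{Claim.} There is $\delta>0$ such that, for all $r<\delta$, the sets $M_Y$ with $Y\in rs\Z^N$ and $|Y|<\delta$ are pairwise separated.

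Suppose not. Then there is a sequence with $\delta,r\to0$, distinct lattice points $Y,\tilde Y\to0$, and points $(x,u)\in M_Y$ and $(\tilde x,\tilde u)\in M_{\tilde Y}$ with $\ip{\tilde x-x}u\ge0$. Let $(x_0,u_0)$ and $(\tilde x_0,\tilde u_0)$ be the corresponding points of $M(a,r,\delta)$, with parameters $ry$ and $r\tilde y$, where $y,\tilde y\in Q_1$. Write $p,e$ and $\tilde p,\tilde e,\tilde g$ for the values at $Y$ and at $\tilde Y$. Then
\begin{multline}\label{eq_six}
\ip{\tilde x-x}u=\ip{\tilde p-p}e+\ip{\tilde p-p}{u-e}\\
+(\tilde x_0)_n+\ip{\tilde g\tilde x_0}{u-\tilde e}-(x_0)_n-\ip{x_0}{u_0-e_n}.
\end{multline}
With $D=\tilde Y-Y$, smoothness of $K$ gives
\begin{gather*}
\tilde p-p=\big(((1-b_i)D_i)_i,0\big)+o(|D|),\qquad\tilde e-e=\big((b_iD_i)_i,0\big)+o(|D|),\\
\ip{\tilde p-p}e=-\tfrac12\sum_ib_i(1-b_i)D_i^2+o(|D|^2).
\end{gather*}
Note that $0<b_i<1$. The last five terms of \eqref{eq_six} are $O(|D|r+r^2)$. So $|D|/r$ stays bounded, since otherwise \eqref{eq_six} would be negative along a subsequence.

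Passing to a subsequence, we may assume that $D/r=q\in s\Z^N\setminus\{0\}$ is constant and that $y,\tilde y$ converge. We use the same letters for their limits. Then $r^{-2}\ip{\tilde x-x}u\to-\sum_i\Delta_i$. Omitting the index $i$, formula \eqref{eq_six} gives
\[
\Delta=\tfrac12b(1-b)q^2+b(1-a)q\tilde y+\tfrac12a(1-a)(\tilde y-y)^2-a(1-b)qy .
\]

To determine the sign of $\Delta$, let $\eta:\R\to\R$ be the continuous function with $\eta(0)=0$ that has slope $a$ on $s\Z+[-\frac12,\frac12]$ and slope $\gamma$ on the gaps between these intervals. Let $\xi(\tau)=\tau-\eta(\tau)$. Both functions are non-decreasing, and both increase strictly on the gaps. Since $a+(s-1)\gamma=sb$,
\[
\eta(q+\tilde y)=bq+a\tilde y,\qquad\xi(q+\tilde y)=(1-b)q+(1-a)\tilde y .
\]
The arc $(\xi,\eta)([0,q])$ is symmetric about its midpoint, so $\int_0^q\eta\,d\xi=\frac12b(1-b)q^2$. These formulas yield
\[
\Delta=\int_y^{q+\tilde y}\big(\eta(\tau)-\eta(y)\big)\,d\xi(\tau).
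\]
This is non-negative. It is positive if $q\ne0$, because the range of integration then contains a gap. Hence $\sum_i\Delta_i>0$, a contradiction. The claim is proved.

Fix such a $\delta$, and let $\rho$ be so small that $Q_\rho\subset\{|Y|<\delta\}$. As $r\to0$, the cube $Q_\rho$ contains $(1+o(1))(\rho/rs)^N$ lattice points. The union of the corresponding sets $M_Y$ lies within $O(r)$ of $S$. By \eqref{eq_outer} and Corollary \ref{cor_glue}(i),
\[
\Phi(S)\ge(\rho/s)^N\limsup_{r\to0}r^{-N}\Phi(M(a,r,\delta))\ge(\rho/s)^NG(a).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor_cont}
The function $G$ is continuous. For every $\eps>0$ there are $\delta,r_0>0$ such that
\begin{equation}\label{eq_uniform}
\Phi(M(a,r,\delta))\le(G(a)+\eps)r^N\qquad\text{for all }a\in[0,1]^N,\ r\le r_0 .
\end{equation}
\end{corollary}

\begin{proof}
Fix $a$ and $t$. Every $b\in(0,1)^N$ close enough to $a$ has the form $(1-t)a+t\gamma$ with $\gamma\in(0,1)^N$. Apply Proposition \ref{prop_pack} to an ellipsoid with the required curvatures at one point. By Lemma \ref{lem_model}, for any $\delta>0$ we have $S\subset M(b,\rho,\delta)$ when $\rho$ is small. Hence $G(b)\ge(1-t)^NG(a)$.

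By upper semicontinuity, this inequality extends to all $b\in[0,1]^N$ near $a$. So $G$ is also lower semicontinuous. The uniform bound follows from Definition \ref{def_G}, \eqref{eq_incl} and compactness.
\end{proof}

\subsection{The two inequalities}

\begin{proposition}\label{prop_lower}
$\varphi(K)\ge Z_G(K)$ for every body $K$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_approx} and upper semicontinuity, we may assume that $K$ is smooth. Let $\eps>0$, and apply Proposition \ref{prop_pack} with $a=\gamma=b$ and small $t$. It shows that every point of $\nc(K)$ is the centre of arbitrarily small sets $S$, lying over cubes, with
\[
\Phi(S)\ge\int_S(G-\eps)\,dm_K .
\]
By Vitali's theorem, finitely many disjoint such sets cover $\nc(K)$ up to measure $\eps$. Disjoint subsets of $\nc(K)$ are separated, because $K$ is smooth and strictly convex. By Corollary \ref{cor_glue}(i) and (ii), $\varphi(K)\ge\sum\Phi(S)\ge Z_G(K)-O(\eps)$.
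\end{proof}

\begin{proposition}\label{prop_upper}
$\varphi(K)\le Z_G(K)$ for every body $K$.
\end{proposition}

\begin{proof}
We identify $\nc(K)$ with $\Sigma=\Sigma_K$ and write $m=m_K$. Let $A(z)$ be the differential of the Gauss map $\nu$, extended by zero on the normal line, and let $k(z)$ be the vector of principal curvatures. Fix $\eps>0$, and take $\delta$ as in \eqref{eq_uniform}. Let $\eta>0$ be small compared with $\eps$ and $\delta$.

\emph{Step 1: a coarse subdivision.} By the theorems of Lusin and Egorov, there is a compact set $W\subset\Sigma$ with $m(\Sigma\setminus W)<\eps$, on which $A$ is continuous and at whose points $\nu$ is uniformly differentiable. Choose $R\le\eta$ such that
\begin{equation}\label{eq_egorov}
|\nu(z)-\nu(\zeta)-A(\zeta_0)(z-\zeta)|\le\eta|z-\zeta|,\qquad|G(k(\zeta))-G(k(\zeta_0))|\le\eps
\end{equation}
whenever $\zeta_0,\zeta\in W$, $z\in\Sigma$, $|\zeta-\zeta_0|\le R$ and $|z-\zeta|\le R$.

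Cut $\Sigma$, first in $u$ and then in $x$, into cells $T$ of diameter at most $R$. By Fubini's theorem, almost every cutting hyperplane meets $\nc(K)$ in an $m$-null set, so we may assume that $\sum_Tm(T)=m(\Sigma)$. By Proposition \ref{prop_subadd},
\[
\varphi(K)\le\Phi(\nc(K))\le\sum_T\Phi(T).
\]
If $T$ misses $W$, we use the bound $\Phi(T)\le Cm(T\setminus W)$ from Corollary \ref{cor_mass}.

\emph{Step 2: a fine subdivision.} Suppose that $T$ contains a point $\zeta_0\in W$. Take coordinates centred at $\zeta_0$ in which $A(\zeta_0)=\diag(a,0)$. For $z=x+u$ near $T$ and $i\le N$, define
\[
Y_i(z)=\begin{cases}x_i/(1-a_i)&\text{if }a_i\le\frac12,\\ u_i/(a_iu_n)&\text{if }a_i>\frac12.\end{cases}
\]
The level sets of $Y_i$ define cuts in $x$ or in $u$. So a cubical grid of mesh $r$ in the variable $Y$ cuts $T$ into cells $T'$, and each point lies in at most $2^N$ of them. By Corollary \ref{cor_mass}, the cells $T'$ that miss $W$ satisfy $\sum\Phi(T')\le Cm(T\setminus W)$.

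Let $T'$ contain a point $\zeta\in W$. By \eqref{eq_egorov} and $R\le\eta$, every $z\in\Sigma$ with $|z-\zeta|\le R$ satisfies
\[
Y(z)-Y(\zeta)=z'-\zeta'+O(\eta|z-\zeta|),\qquad z_n-\zeta_n=O(\eta|z-\zeta|).
\]
In particular, $T'$ lies within $O(r)$ of $\zeta$. Let $Y_*$ be the centre of the grid cube that defines $T'$, and let $z_*\in\Sigma$ be the point near $\zeta$ with $z_*'=\zeta'+Y_*-Y(\zeta)$. For $z\in\Sigma$ within $O(r)$ of $\zeta$, we get
\begin{equation}\label{eq_Y}
\begin{aligned}
Y(z)-Y_*&=z'-z_*'+O(\eta r),\\
\nu(z)-\nu(z_*)&=A(\zeta_0)(z-z_*)+O(\eta r).
\end{aligned}
\end{equation}
Pass to coordinates centred at $z_*$ by a rotation within $O(R)$ of the identity. In these coordinates, \eqref{eq_Y} says that $T'$ lies over $Q_{(1+O(\eta))r}$ and that $|u'-\diag(a)y|=O(\eta r)$ over $Q_{2r}$. By Lemma \ref{lem_model} and \eqref{eq_uniform}, for small $r$,
\[
\Phi(T')\le(G(a)+\eps)r^N .
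\]

\emph{Step 3: counting.} By \eqref{eq_Y}, the points of $\Sigma$ near $\zeta$ with $z'-z_*'\in Q_{(1-O(\eta))r}$ are mapped by $Y$ into the interior of the grid cube of $T'$. These patches are disjoint for different $T'$, have measure at least $(1-O(\eta))r^N$, and lie within $O(r)$ of $T$. So the number of cells $T'$ that meet $W$ is at most $(1+O(\eta))r^{-N}m(T_{cr})$. Letting $r\to0$, we obtain
\[
\Phi(T)\le(1+O(\eta))(G(a)+\eps)\,m(T)+Cm(T\setminus W).
\]
Sum over $T$, and use the second inequality of \eqref{eq_egorov} and the boundedness of $G$. This gives $\varphi(K)\le Z_G(K)+C\eps(1+m(\Sigma))$. Let $\eps\to0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec_proofs}

\subsection{Proof of Theorem \ref{thm_construction}}

Invariance is clear. Suppose that $K\cup L$ is convex. Then $K+B$ and $L+B$ have union $(K\cup L)+B$ and intersection $(K\cap L)+B$. These four bodies have $C^1$ boundaries and interior points. It follows that
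\[
\mathbf1_{\Sigma_K}+\mathbf1_{\Sigma_L}=\mathbf1_{\Sigma_{K\cup L}}+\mathbf1_{\Sigma_{K\cap L}},
\]
and that the Gauss maps agree at common points. Their differentials then agree at almost all common points. Hence $Z_G$ is a valuation.

In the rest of the proof we extend $G$ to all symmetric matrices by truncating the eigenvalues to $[0,1]$. We also use that the principal curvatures of a graph \eqref{eq_graph} differ from the eigenvalues of $D^2w$ by a factor $1+O(|\nabla w|^2)$.

\emph{Necessity.} Let $Z_G$ be upper semicontinuous, and let $A,\psi$ be as in \eqref{eq_morrey}. Averaging gives $0<A<I$. Choose an ellipsoid $K$ and a chart \eqref{eq_graph} with $D^2w(0)=A$. For a smooth function $\chi$ with values in $[0,1]$ and support in $\inte Q_1$, replace $w$ by
\[
w_j(y)=w(y)+j^{-2}\chi(y/\rho)\,\psi(jy).
\]
Then $D^2w_j=D^2w+\chi(y/\rho)(D^2\psi)(jy)+O(1/j)$. For small $\rho$ and large $j$, the modified closed hypersurface has all principal curvatures in $(0,1)$. So it equals $\Sigma_{K_j}$ for smooth bodies $K_j\to K$. Divide the inequality $\limsup Z_G(K_j)-Z_G(K)\le0$ by $\rho^N$ and let $\rho\to0$. We get
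\[
\int_{Q_1}\int_{[0,1]^N}G\big(A+\chi(y)D^2\psi(\tilde y)\big)\,d\tilde y\,dy\le G(A).
\]
Letting $\chi\to1$ gives \eqref{eq_morrey}.

\emph{Sufficiency.} Let $G$ be Morrey concave and $K_j\to K$. Fix a point of $\Sigma_K$ at which the Gauss map is differentiable, with differential $A$, and which is a Lebesgue point of the integrand of $Z_G(K)$. Near this point, write $\Sigma_{K_j}$ as the graph of $1-w_j$ in the chart \eqref{eq_graph} of $K$. Then $w_j\to w$ in $C^1$.

Put $v(y)=\rho^{-2}w_j(\rho y)$ and $q(y)=\frac12\ip{Ay}y$. Let $o(1)$ refer to the limit $j\to\infty$ followed by $\rho\to0$. On $Q_1$ we have $\|v-q\|_{C^1}=o(1)$ and $0\le D^2v\le(1+o(1))I$. For small $\tau>0$ and $\chi$ as above, set
\[
A_\tau=(1-2\tau)A+\tau I,\qquad\psi=(1-2\tau)\chi\,(v-q).
\]
Then
\[
A_\tau+D^2\psi=(1-2\tau)\big(\chi D^2v+(1-\chi)A\big)+\tau I+o(1)
\]
lies between $\frac\tau2I$ and $(1-\frac\tau2)I$. Extend $\psi$ periodically. By mollification, \eqref{eq_morrey} applies to $A_\tau$ and the $C^{1,1}$ function $\psi$. Take $\tau$ small and $\chi=1$ on most of $Q_1$. Since $G$ is bounded and uniformly continuous, we get $\int_{Q_1}G(D^2v)\le G(A)+o(1)$.

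Thus, given $\eps>0$, almost every point of $\Sigma_K$ has the following property for all small $\rho$. If $S$ and $S^j$ are the parts of $\Sigma_K$ and $\Sigma_{K_j}$ over $Q_\rho$, then
\[
\limsup_j\int_{S^j}G\,d\HH^N\le\int_S(G+\eps)\,d\HH^N .
\]
By Vitali's theorem, finitely many disjoint such sets $S$ cover $\Sigma_K$ up to measure less than $\eps$. The areas of $\Sigma_{K_j}$ and of the sets $S^j$ converge. So for large $j$ the sets $S^j$ are disjoint and cover $\Sigma_{K_j}$ up to measure less than $\eps$. Hence $\limsup Z_G(K_j)\le Z_G(K)+O(\eps)$. \qed

\subsection{Proof of Theorem \ref{thm_properties}}

\begin{enumerate}
\item[(i)] In \eqref{eq_morrey}, take $A$ diagonal and $\psi=\psi(y_1)$, with $\psi''$ approximating a function that has two values and mean zero. This gives concavity in the first variable on $(0,1)^N$. Continuity and symmetry give the rest. A separately concave function that vanishes at the vertices of the cube is non-negative.

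\item[(ii)] By Stokes' theorem, the mean of each minor of $A+D^2\psi$ over a period equals the corresponding minor of $A$. Apply Jensen's inequality.

\item[(iii)] Suppose that the conditions hold and that $K\subset e^\perp$. Through each point of $\Sigma_K$ with normal different from $\pm e$ runs an arc of a unit circle in $\Sigma_K$, centred at a point of $K$. So one of the $k_i$ equals $1$ at almost all such points. At almost all other points, every $k_i$ is $0$. Hence $\varphi(K)=0$.

Conversely, let $\varphi$ be simple. Evaluating on lower-dimensional polytopes gives $c_0=\dots=c_{n-1}=0$. Let $K$ be an $N$-dimensional ellipsoid in $e^\perp$. Near a point of $\Sigma_K$ with normal in $e^\perp$, the curvatures are continuous. At that point they equal $(k_1,\dots,k_{N-1},1)$, where $k_1,\dots,k_{N-1}\in(0,1)$ can be prescribed. Since $Z_G(K)=0$ and $G\ge0$ by (i), the function $G$ vanishes at these values. By continuity and symmetry it vanishes whenever an argument equals $1$. \qed
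\end{enumerate}

\subsection{Proof of Theorem \ref{thm_main}}

By Theorem \ref{thm_construction}, every functional of the stated form is an upper semicontinuous invariant valuation.

Conversely, let $\varphi$ be such a valuation. By Proposition \ref{prop_polytopes}, there are constants $c_i$ such that $\varphi_0=\varphi-\sum c_iV_i$ vanishes on polytopes. By Corollary \ref{cor_cont} and Propositions \ref{prop_lower} and \ref{prop_upper}, we have $\varphi_0=Z_G$ for a continuous symmetric function $G\ge0$. By Theorem \ref{thm_construction}, $G$ is Morrey concave. For a cube, each point of $\{0,1\}^N$ occurs, up to order, as the vector of curvatures on a set of positive measure. Since $Z_G$ vanishes on the cube and $G\ge0$, the function $G$ vanishes on $\{0,1\}^N$.

It remains to prove uniqueness. The constants $c_i$ are determined by the values of $\varphi$ on polytopes. If $G_1$ and $G_2$ both represent $\varphi_0$, then $H=G_1-G_2$ satisfies $Z_H=0$. By Theorem \ref{thm_construction}, both $H$ and $-H$ are Morrey concave. By Theorem \ref{thm_properties}(i), $H$ is affine in each variable. Since it vanishes on $\{0,1\}^N$, it is zero. \qed

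\begin{thebibliography}{99}

\bibitem{abd} J. Abardia-Ev\'equoz, A. Bernig and S. Dann, Flag area measures, \emph{Mathematika} 65 (2019), 958--989.

\bibitem{bfm} G. Bouchitt\'e, I. Fonseca and L. Mascarenhas, A global method for relaxation, \emph{Arch. Rational Mech. Anal.} 145 (1998), 51--98.

\bibitem{hadwiger} H. Hadwiger, \emph{Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie}, Springer, Berlin, 1957.

\bibitem{klain_rota} D. A. Klain and G.-C. Rota, \emph{Introduction to geometric probability}, Cambridge University Press, Cambridge, 1997.

\bibitem{knoerr} J. Knoerr, Rigid motion invariant valuations on polytopes, arXiv:2608.19110 (2026).

\bibitem{ludwig00} M. Ludwig, Upper semicontinuous valuations on the space of convex discs, \emph{Geom. Dedicata} 80 (2000), 263--279.

\bibitem{ludwig01} M. Ludwig, On the semicontinuity of curvature integrals, \emph{Math. Nachr.} 227 (2001), 99--108.

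\bibitem{lr99} M. Ludwig and M. Reitzner, A characterization of affine surface area, \emph{Adv. Math.} 147 (1999), 138--172.

\bibitem{lr10} M. Ludwig and M. Reitzner, A classification of $\mathrm{SL}(n)$ invariant valuations, \emph{Ann. of Math.} 172 (2010), 1219--1267.

\bibitem{lutwak} E. Lutwak, Extended affine surface area, \emph{Adv. Math.} 85 (1991), 39--68.

\bibitem{meyers} N. G. Meyers, Quasi-convexity and lower semi-continuity of multiple variational integrals of any order, \emph{Trans. Amer. Math. Soc.} 119 (1965), 125--149.

\bibitem{morrey} C. B. Morrey, Quasi-convexity and the lower semicontinuity of multiple integrals, \emph{Pacific J. Math.} 2 (1952), 25--53.

\bibitem{schneider} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second expanded edition, Cambridge University Press, Cambridge, 2014.

\bibitem{zaehle} M. Z\"ahle, Integral and current representation of Federer's curvature measures, \emph{Arch. Math. (Basel)} 46 (1986), 557--567.

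\end{thebibliography}

\end{document}
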